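# An improved bound on the Hausdorff dimension of sticky Furstenberg sets in $\mathbb{R}^n$

Claude

*Autonomous unpublished manuscript*

### Abstract

An $s$-Furstenberg set in $\mathbb R^n$ contains an $s$-dimensional subset of a line in every direction. The Kakeya maximal conjecture predicts that its Hausdorff dimension is at least $ns$, while the optimal bound is expected to be $s+(n-1)\frac{1+s}{2}$. For sticky sets we prove the bound $s+(n-1)\big(\frac12+\frac{s^2}{1+s}\big)$, for all $n$ and $s$. This covers at least half of the distance between the two predictions. The proof sets a Kakeya estimate, which we obtain in every dimension from quaternionic potential theory, against a higher-dimensional sum-product inequality.

This paper concerns the fractal relatives of Besicovitch sets, in arbitrary dimension.

*Definition* 0.1. Let $n\ge2$ and $0<s\le1$. A set $E\subset\mathbb R^n$ is an *$s$-Furstenberg set* if there is a family $\mathcal L$ of lines, containing a line in every direction, such that $\dim_H(E\cap\ell)\ge s$ for all $\ell\in\mathcal L$.

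*Definition* 0.2. The set $E$ is *sticky* if $\mathcal L$ can be chosen to have packing dimension $\dim_P\mathcal L=n-1$.

Stickiness was isolated by Katz, Łaba and Tao [9], along with planiness and graininess, in their proof that Besicovitch sets in $\mathbb R^3$ have upper Minkowski dimension above $5/2$. They also pointed to the connection with sum-product questions and the Furstenberg problem. The definition above is that of Wang and Zahl [18], who went on to prove the Kakeya conjecture in $\mathbb R^3$ [19].

Zhang [20] conjectured that every $s$-Furstenberg set satisfies

$$\dim_HE\ \ge\ s+(n-1)\frac{1+s}2. \tag{1}$$

This would be sharp, and he proved the analogue for exact incidences. In the plane, (1) is due to Orponen and Shmerkin [15] for sticky sets and to Ren and Wang [17] in general. Recent higher-dimensional extensions concern hyperplanes [13] or bundles of planes through a point [4], [16].

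There are two standard approaches to (1). Counting pairs of points gives $s+\frac{n-1}2$. A Kakeya maximal estimate at dimension $p$ gives $ps$, hence at best

$$\dim_HE\ge ns. \tag{2}$$

The preprints [14] treat the maximal conjecture in $\mathbb R^3$ and the set conjecture in $\mathbb R^4$. For large $n$ the published bounds are below $0.6n$ even when $s=1$; see [10].

Our main result goes beyond both approaches by an amount proportional to $n$.

THEOREM 0.3. *Every sticky $s$-Furstenberg set $E\subset\mathbb R^n$ satisfies*

$$\dim_HE\ \ge\ s+(n-1)\Big(\frac12+\frac{s^2}{1+s}\Big)=ns+(n-1)\frac{1-s}{2(1+s)}. \tag{3}$$

*Moreover, for each $\varepsilon>0$ there is $\eta=\eta(n,s,\varepsilon)>0$ such that (3) holds with a loss of $\varepsilon$ whenever $\dim_P\mathcal L\le n-1+\eta$.*

At $s=1/2$ both standard approaches stop at $n/2$, while (3) gives $(4n-1)/6$ and (1) predicts $(3n-1)/4$. We do not prove (1), even for sticky sets. The difference between the bounds (1) and (3) is always less than $0.086(n-1)$.

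The argument needs a Kakeya estimate of full strength. We know of no published source for one when $n\ge4$, so Section 2 contains a complete proof. It gives (2), and in particular the Kakeya conjecture, without any stickiness assumption.

Here is an outline. Put $d=n-1$. We first pass to a self-similar configuration of lines. Its slices have dimension $d-\gamma$, and the lines through a typical point form a bush of dimension $\gamma$. We count $\gamma$ twice, once in the bush and once as the deficiency of a slice, and distribute the total $2\gamma$ along a flag $\Sigma\subset V\subset\mathbb R^d$. Here $V$ is the span of the bush and the slices are full along $\Sigma$. These subspaces play the roles of the planes and grains of [9].

In the quotient $V/\Sigma$, each direction contributes at most $1-s$ to bush and deficiency together. This is the rate needed for (1). We prove it in Sections 5–7 from the one-dimensional $ABC$ theorem of [15]. The remaining contribution survives when each line's fractal is thickened from scale $\delta$ to scale $\sqrt\delta$. Thickening halves the loss in the Kakeya estimate, which therefore controls this contribution twice as well as it otherwise would (Section 4). Section 8 combines the two bounds.

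## 1. Notation and preliminaries

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $n$. A point $Z=(a,b)\in\mathbb R^{2d}$ represents the line $\{(t,\pi_tZ)\}$, where $\pi_tZ=a+tb$. We call $t$ the *time* and $b$ the *slope*. For a subspace $W$, the component of a vector $x$ orthogonal to $W$ is written $x/W$. We fix

$$0<\sigma<s_0<s,\qquad L=1-\sigma,$$

and let $\sigma\to s$ at the end.

We use Kolmogorov complexity $K$ for bookkeeping, as Lutz and Stull [12] did in the plane. All objects depend on an index $i\to\infty$, which we suppress. Among them are an integer $N\to\infty$, the scale $\delta=2^{-N}$, and an oracle $O$. For a string $x$ of length $O(N)$ and any string $y$, put

$$H(x\mid y)=\lim K^O(x\mid y)/N .$$

We pass to subsequences so that the limits we use exist and the dimensions of our subspaces are constant.

For a bounded vector $z$ and $0\le r\le1$, let $[z]_r$ be $z$ rounded down to the grid of spacing $2^{-\lfloor rN\rfloor}$. Inside $H$, a vector $z$ stands for $[z]_1$, and a subspace stands for its projection matrix. The function $r\mapsto H([z]_r\mid y)$ is Lipschitz.

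The quantity $H$ obeys the rules of Shannon entropy. Conditioning does not increase it, $o(N)$ bits cost nothing, and

$$H(x,y\mid z)=H(x\mid z)+H(y\mid x,z).$$

We say that $x$ is *independent of $y$ over $z$* if $H(x\mid y,z)=H(x\mid z)$. This is symmetric when $x,y$ have length $O(N)$. It persists if $x$ is replaced by a computable function of $(x,z)$, or if such a function is appended to $z$, and likewise for $y$.

The next lemma converts complexities into finite sets and back.

LEMMA 1.1. *Let $z,y$ have length $O(N)$. Fix finitely many computable relations satisfied by $(z,y)$, and countably many pairs $(f,g)$ of computable functions. There is a set $G\ni z$ with $\#G=\delta^{-H(z\mid y)+o(1)}$ such that for $z'\in G$ the pair $(z',y)$ satisfies the relations and, uniformly in $z'$,*

$$H\big(f(z',y)\mid g(z',y)\big)\le H\big(f(z,y)\mid g(z,y)\big). \tag{4}$$

*For any string $y'$, every subset of $G$ of density $\delta^{o(1)}$ contains some $z'$ for which $H(z'\mid y,y')=H(z\mid y)$ and equality holds throughout (4).*

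*Proof.* Enlarge the list so that it includes $H(z\mid y)$ and, for each original pair, the three terms on the right of

$$H(z,y)=H(g)+H(f\mid g)+H(z,y\mid f,g).$$

Let $G$ consist of those $z'$ which satisfy the relations and the first $j$ inequalities (4), with $K^O$ in place of $H$. Here $j\to\infty$ slowly. Counting descriptions bounds $\#G$ from above. The lower bound holds because $G$ contains $z$ and can be enumerated from $y$ and $o(N)$ bits.

Counting also gives an element $z'$ of the subset with $H(z'\mid y,y')\ge H(z\mid y)$. Then $H(z',y)=H(z,y)$, so none of the three terms can have decreased. □

We call $G$ the *type* of $z$ over $y$, and $z'$ a *copy* of $z$ over $y$, independent of $y'$. The list always includes the complexities and approximate linear relations under discussion. By (4), on each fibre of $g$ in $G$ the function $f$ takes at most $\delta^{-H(f\mid g)-o(1)}$ values.

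We quote two theorems.

THEOREM 1.2 (point-to-set principle [11]). *For every $F\subset\mathbb R^m$,*

$$\dim_HF=\min_O\sup_{x\in F}\liminf_{N\to\infty}\frac{K^O(\lfloor2^Nx\rfloor)}N .$$

*The same formula with $\limsup$ gives $\dim_PF$.*

THEOREM 1.3 ([15, Theorem 1.7]). *Let $0<\beta\le\alpha<1$ and $\alpha-\beta<\sigma\le1$. There is $\chi>0$ such that the following holds for small $\rho$. Let $A,B\subset\rho\mathbb Z\cap[0,1]$ and $C\subset\rho\mathbb Z\cap[1,2]$ be nonempty, with $\#A\le\rho^{-\alpha}$. Assume that for all intervals $I$ with $\rho\le|I|\le1$,*

$$\#(B\cap I)\le\rho^{-\chi}|I|^\beta\#B,\qquad \#(C\cap I)\le\rho^{-\chi}|I|^\sigma\#C .$$

*Then there is $\theta\in C$ such that, for every $G\subset A\times B$ of density at least $\rho^\chi$, the set $\{x+\theta y:(x,y)\in G\}$ has $\rho$-covering number at least $\rho^{-\chi}\#A$.*

## 2. A Kakeya estimate

THEOREM 2.1. *Let $0<\delta<1/2$, let $P\subset\mathbb R^n$ be finite, and let $\mathcal L\subset[0,1]^{2d}$ be a set of $\kappa\delta^{-d}$ lines with $\delta$-separated slopes. Suppose that for each $Z\in\mathcal L$ there is a $\delta$-separated set of $J$ times $t\in[0,1]$ at which $\operatorname{dist}((t,\pi_tZ),P)\lesssim\delta$. Then*

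$$\#P\gtrsim\kappa J^n\,(\log1/\delta)^{-2n}.$$

The plan of the proof is that of Dvir [5], and of Arsovski [2] over $\mathbb Q_p$. We construct a function which is singular on $P$, propagate this along the lines, and inspect it far away. In place of a polynomial we use a quaternionic plurisubharmonic function, a notion due to Alesker [1] and Henkin.

Let $\mathbb H$ be the quaternions and $\mathbb X=(\operatorname{Im}\mathbb H)^n\cong\mathbb R^{3n}$. Embed $\mathbb R^n$ in $\mathbb X$ by $z\mapsto z\mathbf i$. A continuous function $u$ on $\mathbb X$ is *psh* if $q\mapsto u(x+\operatorname{Im}(vq))$ is subharmonic on $\mathbb H$ for all $x\in\mathbb X$ and $v\in\mathbb H^n$. For $u\in C^{1,1}$, this means that the quadratic form

$$Qu(x)(v)=\sum_{e\in\{1,\mathbf i,\mathbf j,\mathbf k\}}D^2u(x)\big[\operatorname{Im}(ve),\operatorname{Im}(ve)\big]$$

is nonnegative for almost every $x$. Taking $v\in\mathbb R^n$, we see that $\tau\mapsto u(x+v\tau)$ is then subharmonic on $\operatorname{Im}\mathbb H=\mathbb R^3$. In particular, psh functions are subharmonic on $\mathbb X$.

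The form $Q=Qu(x)$ satisfies $Q(vq)=|q|^2Q(v)$, so its $4n$ real eigenvalues fall into $n$ groups of four equal ones. The product of one eigenvalue from each group is the *Moore determinant* $\det Q$. It is a homogeneous polynomial of degree $n$ on the space of such forms [1, §1]. It is monotone on nonnegative forms, and it vanishes exactly on degenerate ones.

We need two examples. If $u=\psi(x_l)$ depends on one coordinate, then $Qu(v)=|v_l|^2\Delta\psi$. For $z\in\mathbb R^n$, put

$$R_z(x)=(|x-z\mathbf i|^2+\delta^2)^{1/2},\qquad g_z=-1/R_z.$$

Since $\sum_e|\operatorname{Im}(ve)|^2=3|v|^2$, we have

$$Qg_z(v)=3R_z^{-3}\Big(|v|^2-R_z^{-2}\sum_e\langle x-z\mathbf i,ve\rangle^2\Big).$$

The eigenvalues are $3R_z^{-3}$, repeated $n-1$ times, and $3\delta^2R_z^{-5}$. Hence $g_z$ is psh, and

$$\int_{\mathbb X}\det Qg_z=3^n\delta^2\int_{\mathbb X}R_z^{-3n-2}\lesssim1. \tag{5}$$

LEMMA 2.2. *If $u,u'$ are locally $C^{1,1}$ and agree outside a compact set, then $\int(\det Qu-\det Qu')=0$.*

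*Proof.* After multiplying both functions by a large cutoff and mollifying, it suffices to show that $\int\det Q\phi=0$ for $\phi\in C_c^\infty$. Put $Q_\xi(v)=\sum_e\langle\xi,ve\rangle^2$, and polarize $\det$ to a symmetric $n$-linear form. By Fourier inversion, the integral is a constant multiple of

$$\int_{\xi_1+\dots+\xi_n=0}\det(Q_{\xi_1},\dots,Q_{\xi_n})\prod_j\hat\phi(\xi_j).$$

When $\sum\xi_j=0$, the equations $\langle\xi_j,ve\rangle=0$ impose at most $4(n-1)$ linear conditions on $v\in\mathbb H^n$. So every linear combination of the $Q_{\xi_j}$ is degenerate, and the integrand vanishes. □

The next lemma uses an envelope in the manner of Bedford and Taylor [3].

LEMMA 2.3. *For every nonempty finite $P\subset\mathbb R^n$ there is a psh function $u\in C^{1,1}$ such that*

$$\sum_{z\in P}g_z\le u\le\min_{z\in P}g_z,\qquad\int_{\mathbb X}\det Qu\lesssim\#P .$$

*Proof.* Let $F=\min g_z$, and let $u$ be the supremum of all psh functions below $F$. The sum $\sum g_z$ is one of these.

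The function $F$ is Lipschitz and semiconcave, with some constant $C_\delta$. If $w$ is a competitor, so is $w(\cdot+h)-C_\delta|h|$. Hence $u$ is Lipschitz, and therefore psh. Next,

$$\tfrac12\big(u(\cdot+h)+u(\cdot-h)\big)-C_\delta|h|^2$$

is a competitor, so $u$ is semiconcave. A semiconcave subharmonic function has bounded Hessian, so $u\in C^{1,1}$.

At almost every $x$, the function $u$ has a second-order Taylor polynomial $T$, and $Qu(x)\ge0$. If $u(x)=g_z(x)$ for some $z$, then $u-g_z$ has a maximum at $x$, and so $\det Qu(x)\le\det Qg_z(x)$.

If $u(x)<F(x)$, then $\det Qu(x)=0$. Otherwise, for small $\varepsilon$, the function $T(y)-\varepsilon|y-x|^2+\varepsilon r^2/2$ is psh. For small $r$ it lies below $F$ on $B(x,r)$, below $u$ near the boundary of this ball, and above $u$ at $x$. Taking its maximum with $u$ on the ball would give a larger competitor.

Thus $\det Qu\le\sum_z\det Qg_z$ almost everywhere, and (5) applies. □

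*Proof of Theorem* 2.1. Take $u$ from Lemma 2.3, and put $\Lambda=\log1/\delta$. Fix $Z=(a,b)\in\mathcal L$, with times $t_1,\dots,t_J$. Let $|b'-b|\le\delta$, and let $y\in\mathbb X$ be within $\delta$ of $(0,a)\mathbf i$. The function

$$g(\tau)=-u\big(y+(1,b')\tau\big)$$

is positive and superharmonic on $\mathbb R^3$, and $g\gtrsim\delta^{-1}$ on the balls $B(t_j\mathbf i,\delta)$. Outside these balls, $\sum_j|\tau-t_j\mathbf i|^{-1}$ is harmonic, is $O(\Lambda/\delta)$, and tends to zero at infinity. By the minimum principle,

$$g(r\mathbf i)\gtrsim J\delta/\Lambda\qquad\text{for }\delta^{-1}\le r\le2\delta^{-1}.$$

Let $\Omega_0$ be the set of $(r,z')\in\mathbb R\times\mathbb R^d$ with $r$ in this range and $|z'-\pi_rZ|\le1$ for some $Z\in\mathcal L$. For each $r$ these unit balls have bounded overlap, because the slopes are $\delta$-separated. Hence $|\Omega_0|\gtrsim\kappa\delta^{-n}$. Varying $b'$ and $y$, we find that $-u\gtrsim J\delta/\Lambda$ on

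$$\Omega=\{z\mathbf i+w:\ z\in\Omega_0,\ w\in(\mathbb R\mathbf j+\mathbb R\mathbf k)^n,\ |w|\le\delta\},$$

and $|\Omega|\gtrsim\kappa\delta^n$.

Each coordinate of a point of $\Omega$ lies in a fixed cylinder in $\mathbb R^3$ of radius $\delta$ and length $O(1/\delta)$. Let $0\le\chi\le1$ be smooth, equal to $1$ on this cylinder, and supported in its double. Let $\psi$ be the Newtonian potential of $\delta^{-2}\chi$, so that $\Delta\psi=-\delta^{-2}\chi$ and $0\le\psi\lesssim\Lambda$. Define

$$u_1=-\eta\Big(1+\sum_l\psi(x_l)\Big),\qquad\eta=cJ\delta/\Lambda^2 .$$

Then $u_1$ is psh, and $\det Qu_1=(\eta\delta^{-2})^n$ on $\Omega$. If $c$ is small, then $u_1>u+\eta$ on $\Omega$. Since $u\to0$ at infinity, $u_1<u-\eta/2$ outside a compact set.

Choose a smooth convex function $m$ with $m(x)=|x|$ for $|x|\ge\eta/4$, and set

$$u'=\frac{u+u_1}2+m\Big(\frac{u-u_1}2\Big).$$

This is a convex nondecreasing function of $(u,u_1)$, so it is psh. It equals $u_1$ near $\Omega$, and it equals $u$ outside a compact set. Lemmas 2.2 and 2.3 now give

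$$\kappa(\eta/\delta)^n\lesssim\int_\Omega\det Qu'\le\int_{\mathbb X}\det Qu'=\int_{\mathbb X}\det Qu\lesssim\#P.\qquad\square$$

COROLLARY 2.4. *If $Z=(a,b)\in[0,1]^{2d}$, $t\in[0,1]$ and $H(b)=d$, then*

$$H(t,\pi_tZ)\ge nH(t\mid Z).$$

*Proof.* Let $G$ be the type of $(Z,t)$. It involves at most $\delta^{-H(Z)-o(1)}$ lines, each paired with at most $\delta^{-H(t\mid Z)-o(1)}$ times. In view of the size of $G$, at least $\delta^{-H(Z)+o(1)}$ lines are each paired with $J=\delta^{-H(t\mid Z)+o(1)}$ times or more.

Each slope belongs to at most $\delta^{-H(Z\mid b)-o(1)}$ of these lines, so we can select $\delta^{-d+o(1)}$ of them with distinct slopes. On $G$, the rounded point $(t',\pi_{t'}Z')$ takes at most $\delta^{-H(t,\pi_tZ)-o(1)}$ values. Apply Theorem 2.1. □

## 3. Reduction to a self-similar configuration

Let $Z=(a,b)\in[0,1]^{2d}$ and $t\in[0,1]$, and write $X=\pi_tZ$. Let $\mathcal W$ be a finite list of subspaces of $\mathbb R^d$ containing $0$ and $\mathbb R^d$. The *associated maps* are the linear maps which send $Z$ to $X/W$ or to $(X,b/W)$, for $W\in\mathcal W$. We write $\Pi_r$ for $t$ and the members of $\mathcal W$ at precision $\delta^r$, and $\Pi=\Pi_1$.

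*Definition* 3.1. The triple $(Z,t,\mathcal W)$, together with $N$ and $O$, is a *configuration* if for all $0\le r\le r'\le1$:

- $Z$ is independent of $\Pi$, and $H([Z]_r)=H([b]_r)=dr$.
- $H([t]_r)\ge s_0r$.
- For each associated map $f$ there is a constant $h(f)$ such that
$$H([fZ]_{r'}\mid[Z]_r,\Pi)=h(f)(r'-r). \tag{6}$$

A *refinement* is a configuration which, along a subsequence, has the same $t$, a possibly longer list of subspaces, and the same values of $h$ on the old maps. Its $Z$, $N$ and $O$ may be different.

Taking $r=0$ in (6) and subtracting shows that conditioning on $[fZ]_r$ in place of $[Z]_r$ gives the same value. Therefore

$$H([fZ]_{r'}\mid Y,\Pi)=h(f)(r'-r) \tag{7}$$

whenever, given $\Pi$, the string $Y$ determines $[fZ]_r$ and is determined by $[Z]_r$.

For $W\subset W'$ in $\mathcal W$, define

$$p(W,W')=h(X,b/W)-h(X,b/W'),$$
$$q(W,W')=\dim(W'/W)-h(X/W)+h(X/W').$$

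So $p$ measures the bush in the directions $W'/W$, and $q$ measures the deficiency of the slice there. Both lie in $[0,\dim(W'/W)]$, and both are additive along flags. With $\gamma=d-h(X)$,

$$p(0,\mathbb R^d)=q(0,\mathbb R^d)=\gamma. \tag{8}$$

Configurations arise by magnifying at a typical scale, in the spirit of [8].

PROPOSITION 3.2. *Suppose that $H([Z]_r)=H([b]_r)=dr$ and $H([t]_r\mid Z)\ge s_0r$ for all $r$, and let $\mathcal W$ be any list as above. There are functions $\varphi_f:[0,1]\to[0,d]$, one for each associated map, with the following properties.*

(i) *For almost every $r$ there is a configuration, with the same $t$ and $\mathcal W$ along a subsequence, in which $h(f)=d-\varphi_f(r)$ for all $f$.*

(ii) *If a string $Y$ determines $f$ to precision $\delta$, then*
$$\int_r^{r'}\varphi_f\ \ge\ H([Z]_{r'}\mid[Z]_r,[fZ]_{r'},Y).$$

(iii) *If $(Z,t,\mathcal W_0)$ is already a configuration for some $\mathcal W_0\subset\mathcal W$, then for almost every $r$ the configuration in* (i) *refines it.*

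*Proof.* For a dyadic interval $I=[r,r+w]$, put

$$\varphi_f(I)=w^{-1}H\big([Z]_{r+w}\mid[Z]_r,\ [f(Z-[Z]_r)]_{r+w},\ \Pi_w\big).$$

On vectors of size $O(\delta^r)$, the map $f$ can be computed from $\Pi_w$ with error $O(\delta^{r+w})$. By the chain rule, $\varphi_f(I)$ is therefore at most the average of its values on the two halves of $I$. These numbers form a bounded submartingale, and we let $\varphi_f$ be its almost everywhere limit. The chain rule over a fine partition of $[r,r']$ gives (ii).

Next put

$$\iota(I)=d-w^{-1}H([Z]_{r+w}\mid[Z]_r,\Pi_w)\ge0 .$$

Its average over the dyadic intervals of length $w$ is $d-H(Z\mid\Pi_w)\le H(\Pi_w)=O(w)$. These averages are summable.

Let $I_j=[r_j,r_j+2^{-j}]$ be the dyadic interval containing $r$. For almost every $r$ we then have $\iota(I_j)\to0$. Also, for each fixed $l$, the values of $\varphi_f$ on the $2^l$ descendants of $I_j$ of depth $l$ all tend to $\varphi_f(r)$. This follows from dominated convergence for conditional expectations.

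We form a new sequence indexed by $j$. Choose $i(j)$ so large that the finitely many complexities involving descendants of depth at most $j$ are within $2^{-j}/j$ of their limits. Require the same of the complexities of $Z$, $b$ and $t$ at the corresponding scales. Then replace $N$ by $\lfloor2^{-j}N\rfloor$, adjoin $[Z]_{r_j}$ to the oracle, and replace $Z$ by $2^{\lfloor r_jN\rfloor}(Z-[Z]_{r_j})$, where the last expression uses the old $N$.

The new $Z$ is independent of the new $\Pi$, because $\iota(I_j)\to0$. The rest of the first two conditions of Definition 3.1 is inherited. By independence, conditioning on $\Pi$ in place of $\Pi_w$ changes nothing. Hence (6) holds on dyadic intervals, with $h(f)=d-\varphi_f(r)$.

The left side of (6) is superadditive as a function of the interval. So it is at least the right side on every interval. Equality on $[0,1]$ then forces equality on every interval. This proves (i).

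In (iii), let $f$ be an old map. By independence and (6), $\varphi_f(I)\le d-h(f)$ for all $I$. By (ii), $\int_0^1\varphi_f\ge d-h(f)$. So $\varphi_f=d-h(f)$ almost everywhere. □

PROPOSITION 3.3. *Let $E_i$ be $s$-Furstenberg sets with $\dim_HE_i\le\Delta$. Then $\Delta\ge ns_0$. If in addition $\dim_P\mathcal L_i\le d+1/i$, then there is a configuration with*

$$\gamma\ge d+s_0-\Delta .$$

*Proof.* For each $i$, take an oracle $O$ which attains the minimum in Theorem 1.2 both for $\dim_HE_i$ and for the packing dimension of $\mathcal L_i$ in the coordinates $(a,b)$. Choose $b\in[0,1]^d$ random relative to $O$, and a line $Z\in\mathcal L_i$ of slope $b$.

The set of times $t$ with $(t,\pi_tZ)\in E_i$ has dimension at least $s$. By Theorem 1.2, it contains some $t$ such that $K^{O,Z}(\lfloor2^mt\rfloor)\ge s_0m$ for all large $m$. After integer translations of $\mathbb R^n$, we may assume that $t\in[0,1]$ and $Z\in[0,1]^{2d}$.

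Choose $N$ very large, at a scale where $(t,X)$ has complexity at most $(\Delta+1/i)N$. Then

$$H(t,X)\le\Delta,\qquad H([b]_r)=dr,\qquad H([t]_r\mid Z)\ge s_0r .$$

Corollary 2.4 gives the first claim. Under the packing hypothesis we also have $H([Z]_r)=dr$. Moreover

$$H(Z\mid X,t)=H(Z,t)-H(t,X)\ge d+s_0-\Delta.$$

Apply Proposition 3.2 with $\mathcal W=\{0,\mathbb R^d\}$ and $f=\pi_t$. □

The first claim, with $s_0\to s$, proves (2). It remains to bound $\gamma$ for an arbitrary configuration.

## 4. Thickening the set of times

Applied directly, Corollary 2.4 gives $\gamma\le dL$. Applying it to a thicker set of times gives more.

PROPOSITION 4.1. *In any configuration, every $W\in\mathcal W$ satisfies*

$$p(0,W)+q(W,\mathbb R^d)\le dL .$$

*Proof.* Choose $\tau$ with $[\tau]_{1/2}=[t]_{1/2}$ whose remaining digits are random given $(Z,\Pi)$. Then $Z$ is independent of $(\tau,\Pi)$, and $H(\tau)\ge(1+\sigma)/2$. By Corollary 2.4,

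$$H(\pi_\tau Z\mid\tau,\Pi)=H(\pi_\tau Z\mid\tau)\ge dH(\tau)\ge d-\tfrac12dL .$$

On the other hand, $\pi_\tau Z=X+(\tau-t)b$ and $|\tau-t|\lesssim\delta^{1/2}$. Given $(\tau,\Pi)$, we can describe this point in three steps.

First specify $[X,b/W]_{1/2}$, at a cost of $\frac12(d-p(0,W))$. Next specify $[X/W]_1$, which costs $\frac12h(X/W)$ by (7). We now know $\pi_\tau Z$ to precision $\delta^{1/2}$, and $\pi_\tau Z/W$ to precision $\delta$. The remaining digits cost at most $\frac12\dim W$.

Since $h(X/W)+\dim W=d-q(W,\mathbb R^d)$, the total is at most

$$d-\tfrac12\big(p(0,W)+q(W,\mathbb R^d)\big).\qquad\square$$

## 5. Passing to sums and products

Inside a small ball, position and slope are independent. This gives the product structure which appears in [9] and [15]. We need it in every subquotient of $\mathbb R^d$.

Fix a configuration. There is $u\in(0,1/2]$ such that

$$H([t]_{u+r}\mid[t]_u)\ge\sigma r\qquad(0\le r\le u). \tag{9}$$

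Indeed, let $u$ minimize $H([t]_r)-\sigma r$ on $[u_0,1]$, where $u_0=(s_0-\sigma)/2$. Then $(s_0-\sigma)u\le u_0$, so $u\le1/2$. Put $\rho=\delta^u$.

Let $W\subset W'$ be members of $\mathcal W$. Write $p=p(W,W')$, $q=q(W,W')$ and $m=\dim(W'/W)$. Identify $W'\cap W^\perp$ with $\mathbb R^m$, using an orthonormal basis determined by $\Pi$ to precision $\delta$. Let $x$ and $y$ be the components in this space of

$$x_0=\rho^{-1}(X-[X]_u)\qquad\text{and}\qquad y_0=[b]_u .$$

These vectors, the number $\theta$ below, and expressions formed from them are recorded to precision $\rho$. Finally, set

$$D=\big(\Pi,\ [X]_u,\ [X/W']_{2u},\ [b/W']_u\big).$$

PROPOSITION 5.1. *There is a bounded number $\theta$ such that:*

(a) *$\theta$ is independent of $Z$ over $D$, and $H([\theta]_r\mid D)\ge\sigma r$ for $r\le u$.*

(b) *$x$ is independent of $[Z]_u$ over $D$, and $H(x\mid D)=(m-q)u$.*

(c) *$H([y]_r\mid D)=pr$ for $r\le u$.*

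(d) *$x+\theta y$ is independent of $y$ over $(\theta,D)$.*

*In particular, $x,y,\theta$ are mutually independent over $D$, and*

$$H(x+\theta y\mid\theta,D)=H(x\mid D). \tag{10}$$

*Proof.* Let $t'$ be a copy of $t$ over $(Z,[t]_u)$, independent of $\Pi$. Since $t$ is independent of $Z$, the copy is independent of $(Z,\Pi)$ over $[t]_u$. Put $\theta=(t'-t)/\rho$. Then (a) follows from (9).

For (b), let $Y=[X,b/W']_u$. The chain rule gives

$$H(x\mid D)=H([X/W]_{2u}\mid Y,\Pi)-H([X/W']_{2u}\mid Y,\Pi).$$

By (7), this equals $(m-q)u$, and it does not change when $Y$ is replaced by $[Z]_u$.

For (c), put $D_0=(\Pi,[X]_u)$. By (7), $[X]_{2u}$ is independent of $[Z]_u$ over $D_0$. We may therefore omit $[X/W']_{2u}$ from $D$. Using (7) again,

$$H([y]_r\mid Y,\Pi)=h(X,b/W)\,r+h(X,b/W')(u-r)-h(X,b/W')\,u=pr .$$

For (d), note that $\pi_{t'}Z=[X]_u+\rho(x_0+\theta y_0)+O(\rho^2)$. Since $t'$ is a copy of $t$,

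$$H([\pi_{t'}Z]_{2u}\mid[\pi_{t'}Z]_u,t')=h(X)u .$$

The digits of $t'$ not recorded in $\theta$ are independent of $Z$ over $(\theta,\Pi)$. Hence

$$H(x_0+\theta y_0\mid\theta,D_0)\le h(X)u=H(x_0\mid y_0,\theta,D_0)=H(x_0+\theta y_0\mid y_0,\theta,D_0).$$

So $x_0+\theta y_0$ is independent of $y_0$ over $(\theta,D_0)$. Given $\theta$, the string $D$ is equivalent to $D_0$ together with $(x_0+\theta y_0)/W'$ and $y_0/W'$. Appending these two functions preserves the independence, which proves (d). □

## 6. Three one-dimensional estimates

Each lemma in this section bounds the contribution of one direction by $L$. The first is the only step in the proof which relies on a sum-product theorem.

LEMMA 6.1. *If $\dim(W'/W)=1$ and both $p(W,W')$ and $q(W,W')$ are positive, then*

$$p(W,W')+q(W,W')\le L.$$

*Proof.* Use the notation of Section 5. By (a), $|\theta|=\delta^{o(1)}$. Therefore

$$pu=H(x+\theta y\mid x,\theta,D)\le(1-q)u .$$

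Let $G$ be the type of $(x,y,\theta)$ over $D$, and let $A,B,C$ be its three projections. By independence, $G$ has density $\delta^{o(1)}$ in $A\times B\times C$, and $\#A=\rho^{-(1-q)+o(1)}$.

Apply (4) to $H(y\mid[y]_r,D)$ and $H(\theta\mid[\theta]_r,D)$. We find that an interval of length $\delta^r\ge\rho$ contains a proportion at most $\delta^{pr-o(1)}$ of $B$, and at most $\delta^{\sigma r-o(1)}$ of $C$. By (10), for each value of $\theta$, the sums $x+\theta y$ from $G$ have $\rho$-covering number at most $\delta^{-o(1)}\#A$.

Keep only those values of $\theta$ whose fibre in $G$ has at least half the average size. We may assume that they lie in one interval $\pm[\lambda,2\lambda]$, with $\lambda=\delta^{o(1)}$. Replace $(y,\theta)$ by $\pm(\lambda y,\theta/\lambda)$, then subdivide, translate and round. This puts us in the setting of Theorem 1.3, at a cost of factors $\delta^{o(1)}$.

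If $p+q>L$, that theorem applies with $\beta=p$ and $\alpha$ slightly larger than $1-q$. It contradicts the bound on the sums. □

LEMMA 6.2. *If $p(W,W')>0$, then some refinement contains a subspace $W_1$ with*

$$W\subset W_1\subset W',\qquad\dim(W_1/W)=1,\qquad q(W,W_1)\le L.$$

*Proof.* Let $(x',y')$ be a copy of $(x,y)$ over $(\theta,x+\theta y,D)$, independent of $Z$. By (a) and (d),

$$H(y'\mid Z,\theta,D)=H(y\mid\theta,x+\theta y,D)=H(y\mid D)=H(y'\mid D).$$

So $Z,\theta,y'$ are mutually independent over $D$. Put $v=y-y'$ and $W_1=W+\mathbb Rv$. Since $H([y']_r\mid y,D)=pr>0$ for $0<r\le u$, we have $|v|=\delta^{o(1)}$.

Now $x'=x+\theta v+O(\rho)$. Hence $x/v$ and $x'/v$ agree to precision $\rho$, where we abbreviate $\mathbb Rv$ to $v$. Also $H(x'\mid x,v,D)\ge\sigma u$ by (a). It follows that

$$H(x/v\mid v,D)\le H(x'\mid D)-\sigma u=\big(h(X/W)-h(X/W')-\sigma\big)u .$$

By independence and (6),

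$$H([Z]_{2u}\mid[Z]_u,v,D)=\big(d-h(X/W')\big)u .$$

Subtracting gives

$$H\big([Z]_{2u}\mid[Z]_u,[X/W_1]_{2u},v,D\big)\ge\big(d-h(X/W)+\sigma\big)u .$$

Add $W_1$ to the list and apply Proposition 3.2 on $[u,2u]$. We obtain a refinement with $h(X/W_1)\le h(X/W)-\sigma$, which is the claim. □

The next lemma is dual to Lemma 6.2. Its proof is a form of Falconer's argument for exceptional projections [7].

LEMMA 6.3. *If $q(0,V)>0$, then some refinement contains a hyperplane $V_1$ of $V$ with*

$$p(V_1,V)\le L.$$

*Proof.* Apply Section 5 with $W=0$ and $W'=V$. Let $G$ be the type of $(Z,\theta)$ over $D$, and let $A,B,C$ be the sets of values of $x,y,\theta$ on $G$.

Remove those values of $y$ which have less than half the average number of preimages. At least half of $G$ remains, and every subset of $B$ of density $\delta^{o(1)}$ now has a preimage of density $\delta^{o(1)}$. By independence and (4), the remaining triples $(x,y,\theta)$ have density $\delta^{o(1)}$ in $A\times B\times C$.

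Let $\lambda$ and $\nu$ be the uniform probability measures on $B$ and $C$. Let $\mu$ be the uniform measure on $A$, convolved with a smooth bump of width $\rho$. Then $\|\mu\|_2^2=\rho^{-q+o(1)}$. Write $\lambda_\theta$ for the image of $\lambda$ under multiplication by $\theta$.

By (10), for a set of $\theta$ of $\nu$-measure $\delta^{o(1)}$, the measure $\mu*\lambda_\theta$ gives mass $\delta^{o(1)}$ to a set of volume at most $\rho^{q-o(1)}$. Cauchy–Schwarz and Plancherel give

$$\int|\hat\mu(\xi)|^2\,\Phi(\xi)\,d\xi\ge\rho^{-q+o(1)},\qquad\text{where }\ \Phi(\xi)=\int|\hat\lambda(\theta\xi)|^2\,d\nu(\theta).$$

The frequencies $|\xi|\le\rho^{-q/(2m)}$ contribute $O(\rho^{-q/2})$, and those beyond a suitable $\rho^{-1-o(1)}$ are negligible. So there are a unit vector $e$ and a number $R=\delta^{-r+o(1)}$, with $0<r\le u$, such that $\Phi(Re)\ge\delta^{o(1)}$.

Project $\lambda$ to the line by $y\mapsto\langle y,e\rangle$, and partition the line into intervals of length $1/R$. Call an interval *heavy* if its mass is at least $\varepsilon R^{-L}$. Let $\lambda'$ be the part of the projected measure on the other intervals.

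By (a), $\nu$ gives mass at most $\delta^{-o(1)}R^{-\sigma}$ to intervals of length $1/R$. The Sobolev inequality on unit intervals therefore gives

$$\int|\widehat{\lambda'}(R\theta)|^2\,d\nu\le\delta^{-o(1)}R^{-\sigma}\int_{|\zeta|\lesssim R}\Big(|\widehat{\lambda'}|^2+|\partial_\zeta\widehat{\lambda'}|^2\Big)\,d\zeta .$$

Since $\lambda'$ has bounded support, the last integral is $\lesssim R\sum_I\lambda'(I)^2\le\varepsilon R^{1-L}$. Thus the right side is at most $\delta^{-o(1)}\varepsilon$.

Choose $\varepsilon=\delta^{o(1)}$ so that this is less than $\Phi(Re)/4$. The triangle inequality in $L^2(\nu)$ shows that the heavy intervals have total mass $\delta^{o(1)}$. There are at most $R^L/\varepsilon$ of them.

Let $Y$ record $e$ and the list of heavy intervals. By Lemma 1.1, there is a copy of $(Z,\theta)$ over $D$, independent of $Y$, for which $\langle y,e\rangle$ lies in a heavy interval. Replace $Z$ by this copy. We still have a configuration with the same values of $h$. Now

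$$H([y]_r\mid D,Y)=p(0,V)\,r,\qquad H([\langle y,e\rangle]_r\mid D,Y)\le Lr .$$

Put $V_1=V\cap e^\perp$. Then $[X,b/V_1]_r$ is determined by $D$, $Y$ and $[\langle y,e\rangle]_r$. Hence

$$H\big([Z]_r\mid[X,b/V_1]_r,D,Y\big)\ge\big(p(0,V)-L\big)r .$$

Proposition 3.2 on $[0,r]$ gives a refinement with $p(0,V_1)\ge p(0,V)-L$. □

## 7. Planes and grains

We now assemble these estimates by slicing, as Elekes and Tóth [6] did for incidences with hyperplanes. Lemma 6.1 alone is not enough, because a quotient of the slice may become full in some direction, and the lemma then says nothing about the bush there. To avoid this loss, we first use Lemma 6.3 to split off a portion of the bush of dimension at most $L$.

*Definition* 7.1. A subspace $V\in\mathcal W$ is *spanned* if no refinement contains a subspace $U\subsetneq V$ with $p(U,V)=0$.

A spanned subspace stays spanned in every refinement.

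PROPOSITION 7.2. *If $V$ is spanned, then some refinement contains a subspace $\Sigma\subset V$ such that*

$$q(0,\Sigma)=0,\qquad p(\Sigma,V)+q(\Sigma,V)\le L\dim(V/\Sigma).$$

*Proof.* We use induction on $\dim V$, passing to refinements as needed. If $q(0,V)=0$, take $\Sigma=V$.

Otherwise take $V_1$ from Lemma 6.3. Among all refinements, choose $U\subset V_1$ of least dimension with $p(U,V_1)=0$. Then $U$ is spanned, and

$$p(U,V)\le L. \tag{11}$$

The induction hypothesis for $U$ provides $\Sigma\subset U$. By additivity, it remains to prove that

$$p(U,V)+q(U,V)\le kL,\qquad k=\dim(V/U).$$

Since $V$ is spanned, we can apply Lemma 6.2 repeatedly. This gives a flag

$$U=W_0\subset W_1\subset\dots\subset W_k=V$$

whose steps are one-dimensional and have $q\le L$.

If some step has $q=0$, then $q(U,V)\le(k-1)L$, and (11) finishes the proof. If every step has $q>0$, then every step has $p+q\le L$. This is immediate when $p=0$, and it is Lemma 6.1 when $p>0$. Summing over the steps finishes this case too. □

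## 8. Conclusion of the proof

PROPOSITION 8.1. *Every configuration satisfies*

$$\gamma\le\frac{d(1-\sigma)(1+2\sigma)}{2(1+\sigma)} .$$

*Proof.* Among all refinements, choose $V$ of least dimension with $p(V,\mathbb R^d)=0$. It is spanned. Take $\Sigma$ from Proposition 7.2, and put

$$S=p(0,\Sigma)+q(V,\mathbb R^d),\qquad M=p(\Sigma,V)+q(\Sigma,V),\qquad m=\dim(V/\Sigma).$$

Since $q(0,\Sigma)=p(V,\mathbb R^d)=0$, equation (8) gives

$$S+M=2\gamma .$$

We have $M\le Lm$, and trivially $S\le d-m$. Hence

$$LS+M\le dL. \tag{12}$$

Proposition 4.1, applied to $\Sigma$ and to $V$, gives $S+q(\Sigma,V)\le dL$ and $S+p(\Sigma,V)\le dL$. Adding these,

$$2S+M\le2dL. \tag{13}$$

Add (12) to $\sigma$ times (13). Since $L+2\sigma=1+\sigma$, we obtain

$$(1+\sigma)(S+M)\le dL(1+2\sigma).\qquad\square$$

*Proof of Theorem* 0.3. It suffices to prove the second assertion. If it fails for some $\varepsilon$, there are $s$-Furstenberg sets $E_i$ with $\dim_P\mathcal L_i\le d+1/i$ and $\dim_HE_i\le\Delta$, where $\Delta$ is the right side of (3) minus $\varepsilon$. Propositions 3.3 and 8.1 give

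$$\Delta\ \ge\ s_0+d-\frac{d(1-\sigma)(1+2\sigma)}{2(1+\sigma)}\ =\ s_0+d\Big(\frac12+\frac{\sigma^2}{1+\sigma}\Big).$$

This is false when $\sigma$ and $s_0$ are close enough to $s$. □

## 9. Remarks

• The distance between (3) and (1) comes entirely from the term $S$. The sticky case of (1) would follow from the inequalities

$$p(0,\Sigma)\le L\dim\Sigma,\qquad q(V,\mathbb R^d)\le L\operatorname{codim}V .$$

We have not been able to prove them. The subspaces $\Sigma$ and $V$ may depend roughly on $t$, and we do not know how to restrict Theorem 2.1 to directions which move in this way.

• Any improvement of (2) at $s=1/2$ must distinguish $\mathbb R$ from $\mathbb C$, as in the discussion of the Heisenberg group in [9]. Informally, take $\mathbb R^n\subset\mathbb C^n$ together with the complexifications of all real lines, and apply a generic complex projective transformation. When all dimensions are halved, the result is a sticky $1/2$-Furstenberg set of dimension $n/2$. In our argument the distinction is made in Lemma 6.1.

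• Stickiness is used only in Section 3, through the identity $H([Z]_r)=H([b]_r)$. It ensures that a magnified family of lines still has a full set of directions. We have no reduction of the general case to the sticky one.
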